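\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,bbm}
\usepackage[round]{natbib}
\newcommand{\bone}{\mathbbm{1}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{The minimax detection boundary for Chatterjee's dependence coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chatterjee's dependence coefficient $\xi$ can be estimated by a rank correlation, by nearest-neighbour averages or by kernel smoothing, and the resulting tests of independence differ widely in power. In this paper, we determine the best power that any test can guarantee when the marginal distributions are unknown and the conditional distribution function of the copula has Sobolev smoothness $s$.

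We obtain the exact limiting minimax power for every $s>0$, and show that tests based on consistent rank estimators of $\xi$ come arbitrarily close to it. There is a phase transition at $s=1/4$. Above it, the smallest detectable value of $\xi$ has the classical order $n^{-4s/(4s+1)}$, and knowledge of the marginals does not even improve the constant. Below it, the boundary is $n^{-5s/(2s+2)}$, which is polynomially larger than for known marginals. Chatterjee's original test is rate optimal if and only if $s\le1/4$. For $s<1/4$ its minimax efficiency is exactly $2^{-1/5}\approx0.87$, and the optimal test gives the second neighbour a negative weight. We also prove that noiseless relationships with $J$ monotone pieces can be detected uniformly if $J\ll n^{5/4}$, and by no test if $J\gg n^{5/4}$.

The proofs combine a central limit theorem for weighted rank correlations, which needs no regularity of the alternative, with a cluster expansion of the rank likelihood.
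\end{abstract}

\maketitle

\textit{Keywords and Phrases: Dependence measure; Independence testing; Minimax power; Ranks; Cluster expansion.}

\section{Introduction}\label{sec1}

Let $(X_1,Y_1),\ldots,(X_n,Y_n)$ be independent copies of a pair $(X,Y)$ with continuous marginal distribution functions $F_1,F_2$ and copula $C$. The coefficient
\begin{equation}\label{xi}
\xi=\xi(C)=6\int_0^1\!\!\int_0^1\{\partial_1C(u,v)-v\}^2\,du\,dv
\end{equation}
of \citet{DSS} and \citet{Cha} is zero exactly under independence and one exactly when $Y$ is a function of $X$. Every estimator of $\xi$ therefore yields a test of independence, and the power of these tests has been studied intensively.

Chatterjee's rank correlation has no power against the usual contiguous alternatives \citep{CB,SDH}. \citet{ADN} showed, under a H\"older condition of order larger than $1/2$, that it detects $\xi$ at the order $n^{-1/2}$. For a Gaussian correlation this means the order $n^{-1/4}$. \citet{LH} improved the Gaussian rate by averaging over $M$ neighbours. Their exponent approaches $5/16$ in the range $M=o(n^{1/4})$ of their central limit theorem, and $1/2$ for a simulation-based test. \citet{AD} proved a central limit theorem for the kernel estimator of \citet{DSS} under independence and under Gaussian local alternatives, and reached exponents close to $3/8$.

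These comparisons concern particular statistics, mostly along one parametric family. They leave open how small $\xi$ can be if dependence of unknown form is still to be detected, and which estimator should then be used. The Gaussian family cannot decide this, since the attraction of $\xi$ is its sensitivity to complicated relationships. Indeed, \citet{Sur} points out that his statistic performs well in simulations with oscillating signals, and asks for an explanation. Some restriction on the alternatives is unavoidable, because copulas with $\xi=1$ can be arbitrarily close to independence in the weak topology \citep{BD}. In the present paper we answer the question for Sobolev classes of every order $s>0$.

Our first contribution is a limit theory for weighted averages of lagged rank correlations. Up to the treatment of the boundary, this family contains Chatterjee's statistic, the averages of \citet{LH} and kernel-type estimators. We prove a mean squared error bound for every copula, and a central limit theorem under every sequence of alternatives along which $\xi$ is small enough. Neither smoothness nor a density is needed, and the number of lags may be any $M=o(n)$.

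Our main contribution is the exact limit of the minimax power over all tests that are valid for unknown marginals. The detection boundary for $\xi$ is
\begin{equation}\label{rate}
\psi_n=
\begin{cases}
n^{-4s/(4s+1)},& s\ge1/4,\\
n^{-5s/(2s+2)},& s\le1/4.
\end{cases}
\end{equation}
For $s>1/4$ the optimal test uses kernel weights. For $s\le1/4$ Chatterjee's original statistic already attains the optimal rate. For $s<1/4$ the optimal constant is obtained by subtracting the correlation at lag two from the correlation at lag one, whereas averaging the two destroys the power at the boundary. The same mechanism shows that $n^{5/4}$ is the critical number of oscillations for detecting a noiseless relationship.

Minimax testing goes back to \citet{Ing}, and the exact power over ellipsoids in Gaussian white noise is due to \citet{Erm}; see also \citet{IS}. Our kernel and prior for $s>1/4$ are adaptations of theirs. Minimax rates for independence testing were obtained by \citet{BKS}, \citet{ALMM} and \citet{KBW}. These authors impose smoothness on the joint density in the original scale, and their rates have the classical form. Efficient estimation of $\xi$ at a fixed distribution is treated by \citet{DH}. The second rate in \eqref{rate} has no counterpart in this literature. It is caused by the unknown marginals: if they are known, the first rate holds for all $s>0$.

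\section{Weighted rank correlations and their asymptotic distribution}\label{sec2}

Put $U=F_1(X)$ and $V=F_2(Y)$. Let $\tau(u,v)=\pp(V\le v\mid U=u)$, which is a version of $\partial_1C$, and let $\delta(u,v)=\tau(u,v)-v$. We call
\[
\lambda_j=\lambda_j(C)=6\int_0^1\Bigl|\int_0^1\delta(u,v)e^{-2\pi\ii ju}\,du\Bigr|^2dv,\qquad j\in\mathbb Z,
\]
the \emph{spectrum} of $C$. We have $\lambda_0=0$ and, by Parseval's identity, $\sum_j\lambda_j=\xi$.

Arrange the data by increasing $X$-values and let $R_1,\ldots,R_n$ be the ranks of the corresponding $Y$-values. With indices taken modulo $n$, define
\begin{equation}\label{est}
\hat\xi_{n,m}=1-\frac{3}{n(n+1)}\sum_{i=1}^n|R_{i+m}-R_i|,
\qquad
\hat\xi_{n,w}=\sum_{m\ge1}w_m\,\hat\xi_{n,m}.
\end{equation}
Chatterjee's rank correlation differs from $\hat\xi_{n,1}$ by $O(1/n)$, so all results for $\hat\xi_{n,1}$ apply to it. The weights may depend on $n$ and may be negative.

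\begin{assump}\label{asmp}
The weights satisfy $\sum_mw_m=1$ and $\sup_n\sum_mm|w_m-w_{m+1}|<\infty$, and $w_m=0$ for $m>M_n$, where $M_n=o(n)$.
\end{assump}

Let $A_{m,n}$ have the Beta$(m,n-m)$ distribution, and set
\[
\kappa_{n,w}(j)=\sum_mw_m\,\ee\cos(2\pi jA_{m,n}),\qquad
\xi_{n,w}(C)=\sum_j\kappa_{n,w}(j)\lambda_j,\qquad
\sigma_n^2=\frac2{5n}\sum_mw_m^2.
\]
Note that $n\sigma_n\to\infty$, because $\sum_mw_m^2\ge1/M_n$.

\begin{thm}\label{thm:clt}
Suppose that Assumption~\ref{asmp} holds.
\begin{enumerate}
\item[(a)] There is a constant $c$ such that, for all large $n$ and every copula $C$,
\[
\ee_C\{\hat\xi_{n,w}-\xi_{n,w}(C)\}^2\le c\,\{\sigma_n^2+\xi(C)/n\}.
\]
\item[(b)] Under any sequence of copulas $C_n$ with $\xi(C_n)=o(n\sigma_n^2)$,
\[
\sigma_n^{-1}\{\hat\xi_{n,w}-\xi_{n,w}(C_n)\}\stackrel{\mathcal D}{\rightarrow}\mathcal N(0,1).
\]
\end{enumerate}
\end{thm}

The multipliers $\kappa_{n,w}(j)$ are bounded and tend to one for each $j$. Hence part (a) shows that $\hat\xi_{n,w}$ is consistent for $\xi$ under every copula. The associated test rejects independence if
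\begin{equation}\label{test}
T_n:=\hat\xi_{n,w}/\sigma_n>q_{n,1-\alpha},
\end{equation}
where $q_{n,1-\alpha}$ is the $(1-\alpha)$-quantile of $T_n$ for a uniform random permutation. This test has level $\alpha$ for every $n$. By part (b), $q_{n,1-\alpha}$ tends to the normal quantile $u_{1-\alpha}=\Phi^{-1}(1-\alpha)$. The local power is governed by the multipliers, which we describe next.

\begin{prop}\label{prop:mult}
The following expansions hold uniformly in $j\in\mathbb Z$.
\begin{enumerate}
\item[(a)] For fixed $m$, with $x=2\pi|j|/n$,
\[
\ee\cos(2\pi jA_{m,n})=\re\,(1-\ii x)^{-m}+\frac{o(1)}{1+x^2}.
\]
\item[(b)] Let $k$ be even, continuously differentiable and compactly supported, and put $\hat k(y)=\int k(t)e^{\ii ty}dt$. If $w_m=2k(m/M)/M$, where $M\to\infty$ and $M=o(n)$, then $\kappa_{n,w}(j)=\hat k(2\pi jM/n)+o(1)$.
\end{enumerate}
\end{prop}

\begin{remark}[Gaussian alternatives]
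For the Gaussian copula with correlation $\rho\to0$, dominated convergence gives $\delta/\rho\to-\Phi^{-1}(u)\Phi'(\Phi^{-1}(v))$ in $L^2$. Hence $\xi_{n,w}\sim\xi\sim\sqrt3\rho^2/\pi$. Take kernel weights, normalised to sum to one, with bandwidth $h=M/n$. Theorem~\ref{thm:clt} then gives the power $\Phi\{\sqrt3\rho_n^2/(\pi\sigma_n)-u_{1-\alpha}\}+o(1)$, and so the detection boundary $\rho_n\asymp(n^2h)^{-1/4}$. In the range $nh^2\to\infty$ of \citet{AD}, this is smaller than their boundary $(h/n)^{1/4}$, which is determined by boundary effects that the cyclic lags in \eqref{est} remove. It approaches $n^{-1/2}$ if $h\to0$ slowly.
\end{remark}

\section{Minimax power analysis}\label{sec3}

Fix $\alpha\in(0,1)$ and $s,L>0$. We consider the alternatives
\[
\mathcal A(r)=\Bigl\{C:\ \xi(C)\ge r,\quad\sum_j(2\pi|j|)^{2s}\lambda_j(C)\le L\Bigr\}.
\]
The second condition says that $u\mapsto\partial_1C(u,\cdot)\in L^2[0,1]$ lies in a periodic Sobolev ball of order $s$. Nothing is assumed about the variable $v$, and $C$ may be singular. For $s<1/2$ periodicity is no restriction, and jumps are allowed.

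A test is a measurable function $\varphi$ of the original data with values in $[0,1]$. It has level $\alpha$ if $\ee\varphi\le\alpha$ whenever $X$ and $Y$ are independent with continuous marginals. The minimax power is
\[
\beta_n(r)=\sup_{\varphi\text{ of level }\alpha}\ \inf_{C\in\mathcal A(r)}\ \inf_{F_1,F_2}\ \ee_{C,F_1,F_2}\,\varphi,
\]
where $F_1,F_2$ range over all continuous distribution functions. For a finite measure $\mu$ on $[0,\infty)$ with total mass $|\mu|$, put $\rho_m(\mu)=\int\re\,(1-\ii x)^{-m}d\mu(x)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\psi_n$ be given by \eqref{rate}. For all $s,L,r>0$,
\begin{equation}\label{limit}
\beta_n(r\psi_n)\longrightarrow\Phi(D-u_{1-\alpha}),
\end{equation}
where $D\in(0,\infty)$ is defined by
\[
D^2=
\begin{cases}
5\,r^2(r/L)^{2/s},& s<1/4,\\[2mm]
\displaystyle\frac52\inf\Bigl\{\sum_{m\ge1}\rho_m(\mu)^2:\ |\mu|\ge r,\ \int\!\sqrt x\,d\mu(x)\le L\Bigr\},& s=1/4,\\[4mm]
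\displaystyle\frac{5\pi(2s+1)}{2(4s+1)^{1+1/(2s)}}\,r^2(r/L)^{1/(2s)},& s>1/4.
\end{cases}
\]
Moreover, for every $\gamma>0$ there are weights satisfying Assumption~\ref{asmp} such that, for large $n$, the test \eqref{test} has power at least $\Phi(D-u_{1-\alpha})-\gamma$ on all of $\mathcal A(r\psi_n)$.
\end{thm}

In each case $D/r$ is non-decreasing in $r$; for $s=1/4$ this follows by rescaling $\mu$. Consequently, $\beta_n(r_n)\to\alpha$ if $r_n/\psi_n\to0$, and $\beta_n(r_n)\to1$ if $r_n/\psi_n\to\infty$. Thus $\psi_n$ is the detection boundary.

For $s>1/4$ the weights come from a kernel with $\hat k(y)$ close to $(1-|y|^{2s})_+$ and bandwidth of order $n^{-2/(4s+1)}$. For $s=1/4$ finitely many lags suffice. In these two cases the weights depend on $s$ and $L/r$. For $s<1/4$ they do not, and it is enough to consider
\[
\hat\xi_n^{[a]}=a\,\hat\xi_{n,1}-(a-1)\,\hat\xi_{n,2},\qquad a\ge1.
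\]

\begin{cor}\label{cor:chat}
\begin{enumerate}
\item[(a)] Let $s<1/4$. The minimal power over $\mathcal A(r\psi_n)$ of the test based on $\hat\xi_n^{[a]}$ converges to
\[
\Phi\{e(a)D-u_{1-\alpha}\},\qquad e(a)=\frac{2a-1}{\sqrt{2a^2+2(a-1)^2}}.
\]
\item[(b)] Let $s<1/4$. For equal weights on the lags $1,\ldots,M$, with fixed $M\ge2$, the minimal power over $\mathcal A(r\psi_n)$ is at most $\alpha+o(1)$.
\item[(c)] Chatterjee's test is uniformly consistent on $\mathcal A(r_n)$ for all sequences with $r_n/\psi_n\to\infty$ if and only if $s\le1/4$.
\end{enumerate}
\end{cor}

We have $e(1)=1/\sqrt2$, $e(2)=3/\sqrt{10}$ and $e(a)\to1$ as $a\to\infty$. At a given separation, $D$ is proportional to $n^{5/2}$. Chatterjee's test therefore needs asymptotically $2^{1/5}\approx1.15$ times as many observations as the best test, for every $s<1/4$ and every $L$. For $2\hat\xi_{n,1}-\hat\xi_{n,2}$ the factor is $(10/9)^{1/5}\approx1.02$.

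The next result shows that the phase transition is the price of not knowing the marginals.

\begin{prop}\label{prop:known}
If $F_1$ and $F_2$ are known, the detection boundary is $n^{-4s/(4s+1)}$ for every $s>0$. For $s>1/4$ the limit \eqref{limit} is unchanged.
\end{prop}

Finally, we turn to the extreme case $\xi=1$. Let $\mathcal N_J$ be the set of distributions with continuous marginals under which $Y=f(X)$, where the real line can be divided into at most $J$ intervals on each of which $f$ is monotone.

\begin{thm}\label{thm:noiseless}
If $J_n/n^{5/4}\to0$, the power of Chatterjee's test tends to one uniformly on $\mathcal N_{J_n}$. If $J_n/n^{5/4}\to\infty$, every sequence of tests of level $\alpha$ has minimal power at most $\alpha+o(1)$ on $\mathcal N_{J_n}$.
\end{thm}

The proof shows, for example, that for $X$ uniform on $[0,1]$ and integers $B\gg n^{5/4}$, the ranks of a sample from $(X,\cos(2\pi BX))$ are close in total variation to those of an independent sample.

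\section{Outline of the proofs}\label{sec4}

\subsection{The central limit theorem}
Deleting one observation changes a cyclic lag sum by $O(1/n)$. This allows us to replace the $Y$-ranks by the variables $V_i$ under any copula. Given the $X$-sample, the resulting statistic splits into a signal term, a linear term and a degenerate quadratic form. The first two have variance $O(\xi/n)$, and the third is asymptotically normal. The details are in Appendix~\ref{appA}.

\subsection{The upper bounds}
Theorem~\ref{thm:clt} reduces the choice of weights to an extremal problem for the spectrum. If $s<1/4$, the least favourable frequency is much larger than $n$. At such a frequency $\omega$, Proposition~\ref{prop:mult} shows that the first lag retains the fraction $(n/\omega)^2$ of $\xi$, the second lag retains $-(n/\omega)^2$, and later lags are negligible. Solving $\xi(n/\omega)^2\asymp n^{-1/2}$ and $\xi\omega^{2s}\asymp1$ gives the second rate in \eqref{rate}. See Subsection~\ref{sub:upper}.

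\subsection{The lower bounds}
Ramsey's theorem reduces arbitrary tests to rank tests. For $s<1/4$ we build a copula from many independent narrow blocks. A block containing one or two observations then leaves no trace in the ranks, and the first signal comes from three observations in the same block. The ranks do not reveal where these triples are. A cluster expansion turns this into a bound on the second moment of the likelihood ratio with the exact constant (Subsection~\ref{sub:blocks}). Together with the upper bound, this determines the limiting likelihood ratio.

\appendix

\section{Proofs of the results in Section \ref{sec2}}\label{appA}

Throughout the appendices, $c$ denotes a positive constant that does not depend on $n$ or on the copula. Let $(U_i,V_i)$ be the transformed observations, arranged so that $U_1<\cdots<U_n$. Given $\mathcal U=(U_1,\ldots,U_n)$, the $V_i$ are independent with distribution functions $\tau(U_i,\cdot)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm in $L^2$, and put
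\[
e_t(v)=\bone\{v\le t\}-t,\qquad \Gamma(t,t')=\langle e_t,e_{t'}\rangle=t\wedge t'-tt',\qquad g(v,v')=\int_0^1e_t(v)e_t(v')\,dt.
\]
Then $\iint g^2=\iint\Gamma^2=1/90$ and $\int g(v,v')\,dv=0$.

\subsection{Removing the ranks}
Define $Z_i(t)=e_t(V_i)$, $\delta_i=\delta(U_i,\cdot)$ and $W_i=Z_i-\delta_i$. These functions are bounded by one. Given $\mathcal U$, the $W_i$ are independent and centred. For an array $b$, let
\[
\mathcal L[b_{il}]=\frac1n\sum_mw_m\sum_{i=1}^nb_{i,i+m}.
\]
Suppose that the observation at position $p$ is deleted and the lags are recomputed, with the factor $1/n$ unchanged. Only the pairs that contain $p$ or enclose $p$ are affected. Hence $\mathcal L$ changes by at most
\begin{equation}\label{del}
\frac1n\sum_m|w_m|\bigl(|b_{p,p+m}|+|b_{p-m,p}|\bigr)+\frac1n\sum_m|w_m-w_{m+1}|\sum_{l=1}^m|b_{p-l,p-l+m+1}|.
\end{equation}
Since $\sum_m|w_m|\le\sum_mm|w_m-w_{m+1}|\le c$, this is at most $c/n$ for a bounded array.

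\begin{lmm}\label{lem:ranks}
Let $Q(t)=\mathcal L[Z_i(t)Z_l(t)]$. Then $\ee\bigl(\hat\xi_{n,w}-6\int_0^1Q\bigr)^2\le c(\xi+\sigma_n)/n$.
\end{lmm}

\begin{proof}
Let $\hat F$ be the empirical distribution function of the $V_i$. Inserting $|R_i-R_l|=\sum_k(\bone\{V_i\le V_k\}-\bone\{V_l\le V_k\})^2$ in \eqref{est} and expanding gives
\[
\hat\xi_{n,w}=\frac1n+\frac6{n+1}\sum_{k=1}^n\bigl[Q(V_k)-\{\hat F(V_k)-V_k\}^2\bigr].
\]
We have $|Q|\le c$, $\ee\sup_t|\hat F(t)-t|^4\le c/n^2$ and $1/n\le c\sigma_n$. It therefore suffices to bound the second moment of $\Delta=n^{-1}\sum_kq(V_k)$, where $q=Q-\int Q$.

Let $V'$ and $V''$ belong to the first two observations of the unsorted sample, and let $q^-$ be computed after deleting both. Then $V'$, $V''$ and $q^-$ are independent, so that $\ee\{q^-(V')q^-(V'')\}=0$. Moreover, $|q-q^-|\le c/n$ by \eqref{del}. By exchangeability,
\[
\ee\Delta^2\le\frac1n\ee q(V')^2+|\ee\{q(V')q(V'')\}|\le\frac cn\,\ee\!\int_0^1|Q|+\frac c{n^2}.
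\]
Now write $Z_i=\delta_i+W_i$ in $Q$. The part quadratic in $\delta$ has expected $L^1$-norm at most $c\xi$. At each $t$, the mixed part is conditionally centred with variance at most $cn^{-2}\sum_i\delta_i(t)^2$, and the part quadratic in $W$ is conditionally centred with variance at most $c\sigma_n^2$. Hence $\ee\int|Q|\le c(\xi+\sqrt{\xi/n}+\sigma_n)\le c(\xi+\sigma_n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clt}}
We have $6\int Q=S_0+S_1+S_2$, where
\[
S_0=6\mathcal L[\langle\delta_i,\delta_l\rangle],\qquad
S_1=6\mathcal L[\langle\delta_i,W_l\rangle+\langle W_i,\delta_l\rangle],\qquad
S_2=6\mathcal L[\langle W_i,W_l\rangle].
\]
Regard $[0,1)$ as a circle. The arc from a given point of the unsorted sample to its $m$th successor is independent of that point and distributed as $A_{m,n}$. Also
\begin{equation}\label{autocov}
6\int_0^1\langle\delta(u,\cdot),\delta(u+h,\cdot)\rangle\,du=\sum_j\lambda_j\cos(2\pi jh).
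\end{equation}
It follows that $\ee S_0=\xi_{n,w}(C)$.

The position $p$ of a given observation is uniform and independent of $\mathcal U$, so $\ee\|\delta_{p+l}\|^2=\xi/6$ for each $l$. By \eqref{del}, deleting this observation changes $S_0$ by an amount whose modulus is at most $c/n$ and has mean at most $c\xi/n$. The Efron--Stein inequality gives $\var(S_0)\le c\xi/n$. Conditioning on $\mathcal U$ gives $\ee S_1^2\le c\xi/n$.

The conditional covariance function of $W_i$ is $\Gamma_i(t,t')=\tau(U_i,t\wedge t')-\tau(U_i,t)\tau(U_i,t')$, and $\|\Gamma_i-\Gamma\|\le c\|\delta_i\|$. The summands of $S_2$ are conditionally centred and uncorrelated, so
\[
v_n:=\var(S_2\mid\mathcal U)=\frac{36}{n^2}\sum_mw_m^2\sum_i\langle\Gamma_i,\Gamma_{i+m}\rangle,
\qquad \ee|v_n/\sigma_n^2-1|\le c\sqrt\xi.
\]
Together with Lemma~\ref{lem:ranks}, this proves (a).

Under the condition in (b), we have $\xi\to0$, and all terms other than $S_2$ are $o_{\pp}(\sigma_n)$ after centring. We use Proposition~3.2 of \citet{deJ}. It concerns sums $\sum_{i<l}H_{il}$, where $H_{il}$ is a function of the $i$th and $l$th of $n$ independent variables and has conditional mean zero given either of them. The standardised sum is asymptotically standard normal if the sums over distinct indices of $\ee H_{il}^4$, $\ee H_{il}^2H_{ik}^2$ and $\ee H_{il}H_{lk}H_{kp}H_{pi}$ are of smaller order than its squared variance.

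For $S_2$, given $\mathcal U$, all three sums are bounded by $c\operatorname{tr}(P^4)$, where $P$ is the symmetric circulant matrix with entries $|w_m|/n$ at lags $\pm m$. Now
\[
\operatorname{tr}(P^4)\le\|P\|_{\rm op}^2\|P\|_{\rm F}^2\le c\,\sigma_n^2/n^2=o(\sigma_n^4).
\]
Every subsequence has a further subsequence along which $v_n/\sigma_n^2\to1$ almost surely. Along it $S_2/\sigma_n$ is asymptotically standard normal, conditionally and hence unconditionally. This proves (b).\qed

\subsection{Proof of Proposition~\ref{prop:mult}}
(a) Let $p_n$ be the density of $nA_{m,n}$ on $[0,n]$, and let $p(y)=y^{m-1}e^{-y}/(m-1)!$. By dominated convergence, $p_n\to p$ and $p_n''\to p''$ in $L^1(0,\infty)$. For $x>0$, two integrations by parts give
\[
\int p_n(y)\cos(xy)\,dy=x^{-2}\int p_n''(y)\{1-\cos(xy)\}\,dy,
\]
and the same identity holds for $p$. Since $\int p(y)\cos(xy)\,dy=\re\,(1-\ii x)^{-m}$, the error is at most $\min\{\|p_n-p\|_1,2x^{-2}\|p_n''-p''\|_1\}$.

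(b) Let $N_y$ be binomial with parameters $n-2$ and $yM/n$. Summing the beta densities gives
\[
\kappa_{n,w}(j)=\frac{2(n-1)}n\int_0^{n/M}\cos(2\pi jMy/n)\;\ee\,k\Bigl(\frac{1+N_y}M\Bigr)dy.
\]
The expectation tends to $k(y)$ for each $y$. By Chernoff's bound it is dominated by an exponentially decreasing function of $y$. It therefore converges in $L^1(0,\infty)$, which proves the claim.\qed

\section{Proofs of the results in Section \ref{sec3}}\label{appB}

Write $r_n=r\psi_n$ and $\mathcal A_n=\mathcal A(r_n)$.

\subsection{Two reductions}
The first lemma adapts a standard use of Ramsey's theorem for obtaining order-invariant procedures; see \citet{MSM}. A rank test is a test that depends only on $R=(R_1,\ldots,R_n)$.

\begin{lmm}\label{lem:ramsey}
For every test $\varphi$ of level $\alpha$ there is a rank test $\varphi^*$ of level $\alpha$ such that $\ee_C\varphi^*\ge\inf_{F_1,F_2}\ee_{C,F_1,F_2}\varphi$ for every copula $C$.
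\end{lmm}

\begin{proof}
We may assume that $\varphi$ is symmetric in the observations. Fix $\gamma\in(0,1/2)$, and let $E_1,E_1',E_2,E_2',\ldots$ be independent and uniform on $[0,1/2]$. For positive integers $k_1<\cdots<k_n<l_1<\cdots<l_n$ and a permutation $\pi$, put
\[
\bar\varphi(k,l,\pi)=\ee\,\varphi\bigl((k_i+E_i,\ l_{\pi_i}+E_i')_{i\le n}\bigr).
\]
Colour each set of $2n$ positive integers by the vector $(\gamma\lfloor\bar\varphi(k,l,\pi)/\gamma\rfloor)_\pi$. There are finitely many colours. By Ramsey's theorem, there are integers $x_1<\cdots<x_N<y_1<\cdots<y_N$, with $N\ge n^2/\gamma$, all of whose $2n$-subsets have the same colour $(\varphi_\gamma(\pi))_\pi$.

Define a random quantile function by $F_1^{-1}(u)=x_b+E_b+\gamma(Nu-b+1)$ for $(b-1)/N<u\le b/N$. Define $F_2^{-1}$ in the same way from $y_b$ and $E_b'$. Both are strictly increasing, so $F_1$ and $F_2$ are continuous. Except with probability at most $n^2/N$, no two $U_i$ and no two $V_i$ share an interval. Given such a sample, the expectation of $\varphi$ over the random marginals is within $4n\gamma$ of $\bar\varphi(k,l,R)$ for one of the $2n$-subsets, because shifting $E_b$ by at most $\gamma$ changes its law by at most $2\gamma$ in total variation. Hence, for every $C$, the average of $\ee_{C,F_1,F_2}\varphi$ is within $(4n+2)\gamma$ of $\ee_C\varphi_\gamma(R)$. Let $\varphi^*$ be a limit point of $\varphi_\gamma$ as $\gamma\to0$.
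\end{proof}

For a random copula, let $L_n$ be the density of $(V_1,\ldots,V_n)$, averaged over the copula. Under independence this density is one, and $R$ is a function of $(V_1,\ldots,V_n)$. The next lemma also holds if $L_n$ is the averaged density of the whole unsorted sample on $[0,1]^{2n}$. The idea of identifying a likelihood ratio from its second moment is familiar from \citet{Jan}.

\begin{lmm}\label{lem:np}
Let $D>0$, and suppose that the following hold for every $\gamma>0$.
\begin{enumerate}
\item[(U)] There are weights satisfying Assumption~\ref{asmp} such that, for all $z$,
\[
\liminf_n\inf_{C\in\mathcal A_n}\pp_C(T_n>z)\ge\Phi(D-\gamma-z).
\]
\item[(L)] There are random copulas which, for large $n$, lie in $\mathcal A_n$ with probability at least $1-\gamma$ and satisfy $\int L_n^2\le e^{D^2}+\gamma$.
\end{enumerate}
Then both conclusions of Theorem~\ref{thm:main} hold.
\end{lmm}

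\begin{proof}
Condition (U) gives the second conclusion and the lower limit in \eqref{limit}. For the upper limit, let $Z$ be standard normal, $\ell(z)=e^{Dz-D^2/2}$ and $\ell_K=\min(\ell,K)$. The function $\ell_K$ is bounded, continuous, positive and non-decreasing. Expanding the square and using (U), (L) and the null limit of $T_n$, we get
\[
\limsup_n\ee_0\{L_n-\ell_K(T_n)\}^2\le e^{D^2}+\gamma-2(1-\gamma)\,\ee\ell_K(Z+D-\gamma)+\ee\ell_K(Z)^2.
\]
As $\gamma\to0$, the right-hand side tends to $\ee\{\ell(Z)-\ell_K(Z)\}^2$, which tends to zero as $K\to\infty$. Put $b=\ell(u_{1-\alpha})$. Any rank test $\varphi$ of level $\alpha$ satisfies
\[
(1-\gamma)\inf_{C\in\mathcal A_n}\ee_C\varphi\le\ee_0(\varphi L_n)\le b\alpha+\ee_0\{\ell_K(T_n)-b\}_++\ee_0|L_n-\ell_K(T_n)|.
\]
Since $b\alpha+\ee\{\ell(Z)-b\}_+=\Phi(D-u_{1-\alpha})$, Lemma~\ref{lem:ramsey} completes the proof.
\end{proof}

\subsection{The upper bounds}\label{sub:upper}
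To verify (U), it suffices to show that along every sequence $C_n\in\mathcal A_n$ and every subsequence,
\begin{equation}\label{suff}
\liminf\frac{\xi_{n,w}}{\sigma_n}\ge D-\gamma,
\qquad\text{and}\qquad
\liminf\frac{\xi}{n\sigma_n^2}>0\ \Longrightarrow\ \liminf\frac{\xi_{n,w}}\xi>0.
\end{equation}
Indeed, if $\xi=o(n\sigma_n^2)$, then Theorem~\ref{thm:clt}(b) applies. If $\xi\ge cn\sigma_n^2$, then $\sigma_n^2+\xi/n=o(\xi^2)$, and $T_n\to\infty$ in probability by Theorem~\ref{thm:clt}(a). As $T_n$ does not change when the weights are multiplied by a positive number, their sum need only converge to a positive limit.

\subsubsection*{The case $s<1/4$}
Take $w=(a,1-a)$ and put $b=2a-1\ge1$. By Proposition~\ref{prop:mult}(a), uniformly in $x=2\pi|j|/n$,
\begin{equation}\label{kappa2}
\kappa_{n,w}(j)=\{1+o(1)\}\frac{1+bx^2}{(1+x^2)^2}.
\end{equation}
For $s\le1$, the fraction is at least $b/(2b+x^2)\ge b\{(2b)^s+x^{2s}\}^{-1/s}$. The last expression is convex and decreasing in $x^{2s}$. Jensen's inequality for the probabilities $\lambda_j/\xi$ therefore gives
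\begin{equation}\label{jensen}
\xi_{n,w}\ge\{1-o(1)\}\,b\,\xi\Bigl\{(2b)^s+\frac{L}{\xi n^{2s}}\Bigr\}^{-1/s}.
\end{equation}
The right-hand side increases with $\xi$, and $r_nn^{2s}\to0$ because $s<1/4$. Thus, on $\mathcal A_n$,
\[
\frac{\xi_{n,w}}{\sigma_n}\ge\{1-o(1)\}\frac{b\,n^2r_n(r_n/L)^{1/s}}{\sigma_n}\longrightarrow e(a)D.
\]
Since $n\sigma_n^2$ is constant, \eqref{jensen} also gives the second part of \eqref{suff}. Taking $a$ large proves (U).

\subsubsection*{The case $s=1/4$}
Scaling $\mu$ down shows that the infimum defining $D$ may be taken over
\[
\mathcal M=\Bigl\{\mu:\ |\mu|=r,\ \int\sqrt x\,d\mu\le L\Bigr\}.
\]
This set is convex and weakly compact, and each $\rho_m$ is continuous on it. We have $D>0$ because $\rho_1>0$, and $D<\infty$ because $\rho_m$ decays geometrically for a point mass at $x>0$. By compactness, $D_M^2=\frac52\min_{\mathcal M}\sum_{m\le M}\rho_m^2$ increases to $D^2$.

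Fix $M$, let $\mu^*$ attain this minimum, and put $w_m=\rho_m(\mu^*)$ for $m\le M$. By convexity, $\sum_mw_m\rho_m(\mu)\ge\sum_mw_m^2$ on $\mathcal M$. The point mass at zero shows that $\sum_mw_m>0$. For $C\in\mathcal A_n$, the measure with masses $r\lambda_j/\xi$ at the points $2\pi|j|/n$ belongs to $\mathcal M$. Proposition~\ref{prop:mult}(a) now gives $\xi_{n,w}/\sigma_n\ge(\xi/r_n)\{D_M-o(1)\}$. This proves \eqref{suff} for large $M$.

\subsubsection*{The case $s>1/4$}
Put $\hat k_0(y)=(1-|y|^{2s})_+$ and $\Lambda=\{(4s+1)L/r_n\}^{1/(2s)}$. Then $\Lambda\to\infty$ and $M:=n/\Lambda\to\infty$. Convolve $\hat k_0$ with a sufficiently concentrated symmetric probability density whose Fourier transform is smooth and compactly supported. For any $\gamma'>0$, this gives a kernel $k$ as in Proposition~\ref{prop:mult}(b) with $\sup|\hat k-\hat k_0|\le\gamma'$ and
\[
\int\hat k^2\le\int\hat k_0^2=\frac{16s^2}{(2s+1)(4s+1)}.
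\]
For $w_m=2k(m/M)/M$ we obtain $\sigma_n^2\sim2\Lambda(5\pi n^2)^{-1}\int\hat k^2$ and, on $\mathcal A_n$,
\[
\xi_{n,w}\ge\{1-\gamma'-o(1)\}\xi-L\Lambda^{-2s}\ge\Bigl\{\frac{4s}{4s+1}-\gamma'-o(1)\Bigr\}\xi.
\]
This proves \eqref{suff} for small $\gamma'$, since
\begin{equation}\label{Dsmooth}
D^2=\frac{5\pi(2s+1)\,n^2r_n^2}{2(4s+1)\Lambda}.
\end{equation}

\subsection{The lower bound for $s>1/4$}\label{sub:smooth}
Let $\phi_j(u)=\sqrt2\cos(2\pi ju)$ and $\phi_{-j}(u)=\sqrt2\sin(2\pi ju)$ for $j\ge1$. Here and below, the $\zeta_j$ are uniform random signs and the $t_j$ are uniform on $[0,1]$, all independent. Consider the density $1+f$, where
\[
f(u,v)=\sum_{j\ne0}\zeta_j\sqrt{15\nu_j}\,\phi_j(u)e_{t_j}(v),\qquad
\nu_j=\frac{\pi(2s+1)r_n}{2s\Lambda}\,\hat k_0(2\pi j/\Lambda).
\]
Riemann sums and \eqref{Dsmooth} give
\[
\sum\nu_j\sim r_n,\qquad\sum(2\pi|j|)^{2s}\nu_j\to L,\qquad\frac54n^2\sum\nu_j^2\to D^2,\qquad n\max_j\nu_j\to0.
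\]
The $j$th term contributes $90\nu_j\|\Gamma(t_j,\cdot)\|^2$ to $\lambda_j+\lambda_{-j}$, and this contribution has mean $\nu_j$. By Chebyshev's inequality, $\xi/r_n\to1$ and $\sum(2\pi|j|)^{2s}\lambda_j\to L$ in probability.

Given the $t_j$, the function $f$ is a trigonometric polynomial of degree $O(\Lambda)$ in $u$ and a step function with $O(\Lambda)$ steps in $v$. Hence $\sup|f|$ is at most twice the maximum of $|f|$ over $O(\Lambda^2)$ points. Hoeffding's inequality gives $\pp(\sup|f|>1)\le c\Lambda^2e^{-1/(cr_n)}\to0$. We condition on $\sup|f|\le1$, so that $1+f$ is a copula density.

Let $L_n$ be the averaged density of the whole sample. With $f'$ an independent copy of $f$, and expectations taken before conditioning,
\begin{align*}
\{1-o(1)\}\int L_n^2\le\ee e^{n\langle f,f'\rangle}
&=\prod_j\ee\cosh\{15n\nu_j\Gamma(t_j,t_j')\}\\
&=\exp\Bigl[\{1+o(1)\}\frac{225}{180}n^2\sum\nu_j^2\Bigr]\longrightarrow e^{D^2}.
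\end{align*}
Applying this construction with $r$ slightly increased and $L$ slightly decreased proves (L).

\subsection{Block alternatives}\label{sub:blocks}
Divide $[0,1]$ into $B$ blocks of equal length, and let $C_1,\ldots,C_B$ be independent and identically distributed random copulas. Let $U$ be uniform. Given that $U$ lies in block $b$, let $(BU-b+1,V)$ have distribution $C_b$. This defines a random copula.

The indices of the $U_i$ that lie in the same block form an interval, which we call a \emph{cluster}. The clusters form a random partition $\mathcal P$ of $\{1,\ldots,n\}$. Let $h_k$ be the density of the $V$-values of $k$ observations from $C_1$, sorted by the first coordinate and averaged over $C_1$. Put $d_k=h_k-1$, and write $d_I=d_{|I|}((v_i)_{i\in I})$ for an interval $I$. Then
\begin{equation}\label{Lblock}
L_n=\ee\prod_{I\in\mathcal P}(1+d_I).
\end{equation}
The following lemma is the key step for $s<1/4$. Its proof is an elementary form of the polymer expansions of statistical mechanics.

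\begin{lmm}\label{lem:cluster}
Suppose that $d_1=d_2=0$ and $|d_k|\le\theta\,2^kk!$ for $k\ge3$, where $\theta\le1$. If $\eta=n/B$ is smaller than an absolute constant, then
\[
\log\int L_n^2\le\frac{n\eta^4}{36}\sum_{l=-2}^{2}\Bigl|\int d_{\{3,4,5\}}\,d_{\{3+l,4+l,5+l\}}\Bigr|+c\,n\theta^2\eta^5.
\]
\end{lmm}

\begin{proof}
The probability that the successive cluster sizes are $k_1,\ldots,k_p$ equals
\[
\binom Bp\frac{n!}{B^nk_1!\cdots k_p!}.
\]
Let $\mathcal I$ be a family of disjoint intervals, and put $m=\sum_{I\in\mathcal I}(|I|-1)$. Contracting each $I\in\mathcal I$ to a point maps the partitions containing $\mathcal I$ injectively into partitions of $n-m$ points, and preserves $p$. Comparing the probabilities for the sample sizes $n$ and $n-m$ gives
\begin{equation}\label{incl}
\pp(\mathcal I\subset\mathcal P)\le\frac{n!}{(n-m)!\,B^m}\prod_{I\in\mathcal I}\frac1{|I|!}\le\prod_{I\in\mathcal I}\frac{\eta^{|I|-1}}{|I|!}.
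\end{equation}
Expanding \eqref{Lblock} yields
\[
\int L_n^2=\sum_{\mathcal I,\mathcal I'}\pp(\mathcal I\subset\mathcal P)\,\pp(\mathcal I'\subset\mathcal P)\int\prod_{I\in\mathcal I}d_I\prod_{I\in\mathcal I'}d_I,
\]
where $\mathcal I$ and $\mathcal I'$ range over families of disjoint intervals of length at least three.

Join an interval of $\mathcal I$ to an interval of $\mathcal I'$ if they intersect. The integral factorises over the connected components. To a component $\mathcal G$, in which each interval is labelled by its family, assign the weight
\[
z(\mathcal G)=\Bigl|\int\prod_{I\in\mathcal G}d_I\Bigr|\prod_{I\in\mathcal G}\frac{\eta^{|I|-1}}{|I|!}.
\]
The pair $(\mathcal I,\mathcal I')$ is determined by its set of components. Hence \eqref{incl} gives
\[
\int L_n^2\le\prod_{\mathcal G}\{1+z(\mathcal G)\}\le\exp\sum_{\mathcal G}z(\mathcal G),
\]
where $\mathcal G$ ranges over all possible components.

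A component with one interval has weight zero, since $\int d_I=0$. Consider a component with $q\ge2$ intervals whose lengths sum to $N\ge3q$. If $N=6$, it consists of two intersecting triples, and these components give the first term of the bound. In general, its weight is at most $\theta^22^N\eta^{N-q}\le\theta^22^N\eta^{\lceil2N/3\rceil}$. A component is determined by its leftmost point and by recording, for $N$ consecutive points and both families, whether the point starts an interval, continues one or is uncovered. There are thus at most $n9^N$ components with a given $N$. For small $\eta$, the terms with $N\ge7$ sum to at most $cn\theta^2\eta^5$.
\end{proof}

For Theorem~\ref{thm:main} we let $C_b$ have the density
\begin{equation}\label{cosblock}
1+\zeta_b\,\varepsilon\cos(2\pi K_bx)\,e_{t_b}(v),\qquad (x,v)\in[0,1]^2.
\end{equation}
Here $\varepsilon\le1$, and the positive integers $K_b$ are independent, identically distributed and independent of the $\zeta_b$ and $t_b$. The frequency in block $b$ is $\omega_b=2\pi K_bB$. Put $q_b=90\|\Gamma(t_b,\cdot)\|^2$, which is bounded and has mean one.

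\begin{lmm}\label{lem:sob}
For $s<1/2$, the random copula defined by \eqref{cosblock} satisfies
\[
\xi=\frac{\varepsilon^2}{30B}\sum_bq_b,\qquad
\Bigl\{\sum_j(2\pi|j|)^{2s}\lambda_j\Bigr\}^{1/2}\le\Bigl\{\frac{\varepsilon^2}{30B}\sum_b\omega_b^{2s}q_b\Bigr\}^{1/2}+\Delta,
\]
where $\ee\Delta^2\le c\,\varepsilon^2B^{2s}$ and $c$ depends only on $s$.
\end{lmm}

\begin{proof}
We have $\delta=\sum_b\zeta_b\delta^{(b)}$, where $\delta^{(b)}(u,v)=\varepsilon\cos(\omega_bu)\Gamma(t_b,v)$ on block $b$ and zero elsewhere. The supports are disjoint, and $6\|\delta^{(b)}\|^2=\varepsilon^2q_b/(30B)$. This gives the formula for $\xi$.

Let $\mathcal D$ multiply the $j$th Fourier coefficient in $u$ by $(2\pi|j|)^s$. By the triangle inequality, the second claim holds with $\Delta=\sqrt6\,\|\sum_b\zeta_b(\mathcal D-\omega_b^s)\delta^{(b)}\|$. Put $y_j=\bigl||j|/B-K_b\bigr|$. The $j$th Fourier coefficient of $\delta^{(b)}$ has modulus at most $c\varepsilon/\{B(1+y_j)\}$, and $|(2\pi|j|)^s-\omega_b^s|\le(2\pi By_j)^s$. Since $s<1/2$, we have $\sum_j(1+y_j)^{2s-2}\le cB$. Hence $\|(\mathcal D-\omega_b^s)\delta^{(b)}\|^2\le c\varepsilon^2B^{2s-1}$. Averaging over the signs removes the cross terms in $\Delta^2$, and summing over $b$ completes the proof.
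\end{proof}

\subsection{The lower bound for $s<1/4$}
Fix $r'>r$, $L'<L$ and an integer $K$, and put $r_n'=r'\psi_n$. In \eqref{cosblock} take $K_b=K$ and $\varepsilon^2=30r_n'$. Choose $B$ such that $\omega=2\pi KB\sim(L'/r_n')^{1/(2s)}$. Since $s<1/4$, we have $\eta=n/B\to0$. In Lemma~\ref{lem:sob}, $\ee\Delta^2\le cK^{-2s}$. By the law of large numbers and Markov's inequality, the copula lies in $\mathcal A_n$ with probability at least $1-\gamma$ if $K$ and $n$ are large.

Let $x_1<\cdots<x_k$ be uniform order statistics and $a(x)=\cos(2\pi Kx)$. Averaging over the sign gives
\[
d_k=\sum_{\substack{S\subset\{1,\ldots,k\}\\|S|\ge2\text{ even}}}\varepsilon^{|S|}\;\ee\prod_{i\in S}a(x_i)\int_0^1\prod_{i\in S}e_t(v_i)\,dt.
\]
Thus $|d_k|\le\varepsilon^22^k$ and $d_1=0$. Also $d_2=0$, because $\ee\{a(x_1)a(x_2)\}=(\int a)^2=0$ for $k=2$.

Let $A(x)=\int_0^xa$ and $\bar a=\int_0^1A^2=1/\{2(2\pi K)^2\}$. For $k=3$, using $A(1)=0$, we find
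\[
\ee\{a(x_1)a(x_2)\}=\ee\{a(x_2)a(x_3)\}=3\bar a,\qquad \ee\{a(x_1)a(x_3)\}=-6\bar a.
\]
Therefore
\[
d_3=3\bar a\varepsilon^2\{g(v_1,v_2)+g(v_2,v_3)-2g(v_1,v_3)\}.
\]
The functions $g(v_i,v_l)$ for different pairs are orthogonal and have squared norm $1/90$. The sum over $l$ in Lemma~\ref{lem:cluster} thus equals $9\bar a^2\varepsilon^4(0+1+6+1+0)/90$. With $\theta=\varepsilon^2$ and $\bar a\eta^2=(n/\omega)^2/2$, we obtain
\[
\log\int L_n^2\le\{1+O(\eta)\}\frac{n\eta^4\bar a^2\varepsilon^4}{45}=\{1+O(\eta)\}\,5n\,r_n'^2\Bigl(\frac n\omega\Bigr)^4\longrightarrow5r'^2(r'/L')^{2/s}.
\]
Taking $r'$ and $L'$ close to $r$ and $L$ proves (L).

\subsection{The lower bound for $s=1/4$}
\subsubsection*{Choice of the spectrum}
We first show that the infimum defining $D$ is approached by measures $\mu$ that have finite support in $2\pi\mathbb Q\cap(0,\infty)$ and satisfy $|\mu|>r$ and $\int\sqrt x\,d\mu<L$.

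Start from an almost minimal $\mu$. It has no atom at zero, since $\rho_m(\mu)\to\mu(\{0\})$. Both constraints become strict after a convex combination that gives small weight to a mass $2r$ at a small $x>0$. Next, for $x>0$ the function
\[
\vartheta\mapsto1+2\sum_{m\ge1}\re\,(1-\ii x)^{-m}\cos(m\vartheta)
\]
is an average of two Poisson kernels and hence non-negative. By Parseval's identity, $|\mu|^2+2\sum_m\rho_m(\mu)^2$ is therefore monotone in $\mu$. We may thus restrict $\mu$ to a compact subset of $(0,\infty)$ at an arbitrarily small cost. On such a set the series converges geometrically, so $\mu$ can be discretised.

Fix such a $\mu$, and let $K$ be a large integer with $Kx/(2\pi)\in\mathbb N$ on its support. In \eqref{cosblock} take
\[
B=\lfloor n/K\rfloor,\qquad \varepsilon^2=30|\mu|/\sqrt n,\qquad K_b=Kx_b/(2\pi),
\]
where the $x_b$ have law $\mu/|\mu|$. In Lemma~\ref{lem:sob}, $\ee\Delta^2\le cK^{-1/2}$. As before, the copula lies in $\mathcal A_n$ with probability at least $1-\gamma$ if $K$ and $n$ are large.

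\subsubsection*{The second moment}
Let $b(i)$ be the block of $U_i$ and $a_i=\cos(\omega_{b(i)}U_i)$. Mark an independent copy of the copula and the sample by primes. Then
\[
\int L_n^2=\ee\prod_i\{1+\zeta_{b(i)}\zeta'_{b'(i)}y_i\},\qquad y_i=\varepsilon^2a_ia_i'\,\Gamma(t_{b(i)},t'_{b'(i)}).
\]
Call a maximal interval on which both $b(i)$ and $b'(i)$ are constant a \emph{cell}. Each successive cell involves a new block, so the products of signs belonging to different cells are independent. We use $\log(1+y)\le y-y^2/2+|y|^3$, $\cosh y\le e^{y^2/2}$ and $n\varepsilon^6\to0$. With $\chi_{im}=a_ia_{i+m}\bone\{b(i)=b(i+m)\}$, this gives $\int L_n^2\le\{1+o(1)\}\ee e^{H_n}$, where
\[
H_n=\sum_{\substack{i<l\\ \text{in one cell}}}y_iy_l=\varepsilon^4\sum_{m\ge1}\sum_{i\le n-m}\chi_{im}\chi_{im}'\,\Gamma(t_{b(i)},t'_{b'(i)})^2.
\]

Let $N_i$ be the size of the cluster containing $i$. For a uniformly chosen $i$, the variable $N_i-1$ is binomial with parameters $n-1$ and $1/B$. Since $|H_n|\le cn^{-1}\sum_iN_i$, Jensen's inequality shows that $\ee e^{2|H_n|}$ is bounded. Moreover, the terms with $m>M$ contribute at most $cn^{-1}\sum_i(N_i-M)_+$, whose mean is small for large $M$, uniformly in $n$.

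Now fix $m$, and let $i/n$ and $l/n$ tend to distinct points of $(0,1)$. The scaled increments $n(U_{i+m}-U_i)$ and $n(U_{l+m}-U_l)$ tend in law to independent copies of a Gamma$(m)$ variable $G_m$. Given these increments, $(U_i,U_l)$ is an affine image of a Dirichlet vector. After centring and scaling by $\sqrt n$, it converges in total variation to a non-degenerate normal law. As $B/\sqrt n\to\infty$, the positions of $U_i$ and $U_l$ within their blocks are asymptotically uniform, and independent of each other and of the increments.

It follows that the $i$th and $l$th summands of $H_n$ are asymptotically independent, and that $2|\mu|\ee\chi_{im}$ tends to
\[
\rho_{m,K}=\int\ee\Bigl[\frac2K\int_0^{(K-G_m)_+}\cos(xy)\cos\{x(y+G_m)\}\,dy\Bigr]d\mu(x).
\]
The summands are bounded, so their average over $i$ converges in $L^2$. Since $n\varepsilon^4=900|\mu|^2$ and $\iint\Gamma^2=1/90$, we conclude that $H_n\to\frac52\sum_m\rho_{m,K}^2$ in probability. By uniform integrability,
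\[
\limsup_n\log\int L_n^2\le\frac52\sum_m\rho_{m,K}^2.
\]

\subsubsection*{The limit $K\to\infty$}
Evaluating the inner integral gives, uniformly in $m$,
\[
\rho_{m,K}=\int\ee\{(1-G_m/K)_+\cos(xG_m)\}\,d\mu(x)+O(1/K).
\]
Hence $\rho_{m,K}\to\rho_m(\mu)$ for each $m$. The function $(1-|t|/K)_+$ is the characteristic function of a variable $Y_K$ with the Fej\'er density, and $\pp(|Y_K|>y)\le c/(Ky)$. The expectation above equals $\ee\re\{1-\ii(x+Y_K)\}^{-m}$. Its modulus is therefore at most $q^m+c/K$, where $q<1$ depends only on $\mu$. We also have $|\rho_{m,K}|\le c\,\pp(G_m<K)$, and $\sum_{m>2K}\pp(G_m<K)\to0$. Using the first bound for $m\le2K$ and the second for $m>2K$ yields $\sum_m\rho_{m,K}^2\to\sum_m\rho_m(\mu)^2$.

This proves (L). By Lemma~\ref{lem:np}, the proof of Theorem~\ref{thm:main} is complete.\qed

\subsection{Proof of Corollary~\ref{cor:chat}}
The lower limit in (a) was proved in Subsection~\ref{sub:upper}. For the upper limit, take the density $1+\varepsilon\cos(2\pi ju)\cos(\pi v)$, whose spectrum is concentrated at $\pm j$. Choose $\varepsilon$ such that $\xi=r_n$, and let $j$ be the largest integer with $(2\pi j)^{2s}r_n\le L$. Then $x=2\pi j/n\to\infty$. By \eqref{kappa2}, $\xi_{n,w}/\sigma_n\to e(a)D$, and Theorem~\ref{thm:clt}(b) gives (a).

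For $M\ge2$ we have $\sum_{m\le M}\re\,(1-\ii x)^{-m}=O(x^{-3})$. With equal weights, the same alternatives therefore satisfy $\xi_{n,w}=o(r_n/x^2)=o(\sigma_n)$. This proves (b).

For $s\le1/4$ and $r_n/\psi_n\to\infty$, the bound \eqref{jensen} with $a=1$ shows that $\sqrt n\,\xi_{n,w}\to\infty$ uniformly on $\mathcal A(r_n)$. Consistency follows from Theorem~\ref{thm:clt}(a). For $s>1/4$, choose $\psi_n\ll r_n\ll n^{-1/2}$ and $C_n\in\mathcal A(r_n)$ with $\xi=r_n$. Then $|\xi_{n,w}|\le r_n=o(\sigma_n)$, and the power tends to $\alpha$. This proves (c).\qed

\subsection{Proof of Proposition~\ref{prop:known}}
Subsection~\ref{sub:smooth} bounds the second moment for the whole sample with uniform marginals. The proof of Lemma~\ref{lem:np} then applies to all tests based on this sample, which gives the second claim.

With $r_n=rn^{-4s/(4s+1)}$, the calculation in Subsection~\ref{sub:smooth} is valid for every $s>0$. The average power of a test of level $\alpha$ is at most $\alpha+(\int L_n^2-1)^{1/2}$. Letting $r\to0$ gives the lower bound on the boundary.

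For the upper bound, take the U-statistic with kernel $6g(v,v')\sum_{|j|\le J}\cos\{2\pi j(u-u')\}$. Its mean is $\sum_{|j|\le J}\lambda_j\ge\xi-L(2\pi J)^{-2s}$. The kernel has second moment at most $cJ$, and its conditional mean given one observation has second moment at most $c\xi$. The variance is thus at most $c(J/n^2+\xi/n)$. Chebyshev's inequality with $J\asymp n^{2/(4s+1)}$ completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:noiseless}}
For a distribution in $\mathcal N_J$ we have $\xi=1$ and $V=\tilde f(U)$, where $\tilde f$ has total variation at most $2J$ on the circle. By \eqref{autocov},
\[
\sum_j\lambda_j\{1-\cos(2\pi jh)\}=3\int_0^1|\tilde f(u+h)-\tilde f(u)|\,du\le6Jh.
\]
Average this over $0\le h\le1/(12J)$. For $|j|>12J$ the average of $1-\cos(2\pi jh)$ is at least $1/2$, so $\sum_{|j|>12J}\lambda_j\le1/2$. By \eqref{kappa2} with $a=1$, it follows that $\xi_{n,w}\ge c\min(1,n^2/J^2)$. If $J=o(n^{5/4})$, this is of larger order than $n^{-1/2}$, and Theorem~\ref{thm:clt}(a) gives the first claim.

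For the second claim, take $B=\lfloor J_n/2\rfloor$ blocks, and let every $C_b$ be the law of $(x,|2x-1|)$ for uniform $x$. This gives the copula of $(U,\cos(2\pi BU))$. With any continuous marginals, the distribution belongs to $\mathcal N_{J_n}$.

Before sorting, the $V$-values in a block are independent and uniform. Hence $h_1=1$, and the symmetrisation of each $h_k$ equals one, so that $h_k\le k!$. The reflection $x\mapsto1-x$ shows that $h_2$ is symmetric, and therefore $h_2=1$. Lemma~\ref{lem:cluster} with $\theta=1$ gives $\log\int L_n^2\le cn^5/B^4\to0$. Thus $\int|L_n-1|\to0$, and every rank test of level $\alpha$ has power at most $\alpha+o(1)$. Lemma~\ref{lem:ramsey} extends the conclusion to all tests.\qed

\begin{thebibliography}{99}
\bibitem[Albert et~al.(2022)]{ALMM} Albert, M., Laurent, B., Marrel, A. and Meynaoui, A. (2022). Adaptive test of independence based on HSIC measures. \emph{Ann. Statist.} 50, 858--879.
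\bibitem[Auddy et~al.(2024)]{ADN} Auddy, A., Deb, N. and Nandy, S. (2024). Exact detection thresholds and minimax optimality of Chatterjee's correlation coefficient. \emph{Bernoulli} 30, 1640--1668.
\bibitem[Azadkia and Dette(2026)]{AD} Azadkia, M. and Dette, H. (2026). Kernel estimation of Chatterjee's dependence coefficient. arXiv:2602.14206.
\bibitem[Berrett et~al.(2021)]{BKS} Berrett, T.~B., Kontoyiannis, I. and Samworth, R.~J. (2021). Optimal rates for independence testing via U-statistic permutation tests. \emph{Ann. Statist.} 49, 2457--2490.
\bibitem[B\"ucher and Dette(2024)]{BD} B\"ucher, A. and Dette, H. (2024). On the lack of weak continuity of Chatterjee's correlation coefficient. arXiv:2410.11418.
\bibitem[Cao and Bickel(2020)]{CB} Cao, S. and Bickel, P.~J. (2020). Correlations with tailored extremal properties. arXiv:2008.10177.
\bibitem[Chatterjee(2021)]{Cha} Chatterjee, S. (2021). A new coefficient of correlation. \emph{J. Amer. Statist. Assoc.} 116, 2009--2022.
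\bibitem[Chatterjee(2022)]{Sur} Chatterjee, S. (2022). A survey of some recent developments in measures of association. arXiv:2211.04702.
\bibitem[de~Jong(1987)]{deJ} de Jong, P. (1987). A central limit theorem for generalized quadratic forms. \emph{Probab. Theory Related Fields} 75, 261--277.
\bibitem[Dette and Han(2026)]{DH} Dette, H. and Han, F. (2026). Efficient estimation of measures of functional dependence. arXiv:2610.25421.
\bibitem[Dette et~al.(2013)]{DSS} Dette, H., Siburg, K.~F. and Stoimenov, P.~A. (2013). A copula-based non-parametric measure of regression dependence. \emph{Scand. J. Stat.} 40, 21--41.
\bibitem[Ermakov(1990)]{Erm} Ermakov, M.~S. (1990). Minimax detection of a signal in a Gaussian white noise. \emph{Theory Probab. Appl.} 35, 667--679.
\bibitem[Ingster(1987)]{Ing} Ingster, Yu.~I. (1987). Minimax testing of nonparametric hypotheses on a distribution density in the $L_p$ metrics. \emph{Theory Probab. Appl.} 31, 333--337.
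\bibitem[Ingster and Suslina(2003)]{IS} Ingster, Yu.~I. and Suslina, I.~A. (2003). \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, New York.
\bibitem[Janson(1995)]{Jan} Janson, S. (1995). Random regular graphs: asymptotic distributions and contiguity. \emph{Combin. Probab. Comput.} 4, 369--405.
\bibitem[Kim et~al.(2022)]{KBW} Kim, I., Balakrishnan, S. and Wasserman, L. (2022). Minimax optimality of permutation tests. \emph{Ann. Statist.} 50, 225--251.
\bibitem[Lin and Han(2023)]{LH} Lin, Z. and Han, F. (2023). On boosting the power of Chatterjee's rank correlation. \emph{Biometrika} 110, 283--299.
\bibitem[Moran et~al.(1985)]{MSM} Moran, S., Snir, M. and Manber, U. (1985). Applications of Ramsey's theorem to decision tree complexity. \emph{J. ACM} 32, 938--949.
\bibitem[Shi et~al.(2022)]{SDH} Shi, H., Drton, M. and Han, F. (2022). On the power of Chatterjee's rank correlation. \emph{Biometrika} 109, 317--333.
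\end{thebibliography}

\end{document}
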